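\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dGamma}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\nabla^{\perp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Superfluidity of one-dimensional bosons]{Superfluidity of one-dimensional bosons in a bounded external potential}
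\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ground state of weakly repulsive bosons on a ring, in a bounded external potential which may be periodic, quasi-periodic or random. Assuming that the chemical potential is high enough to fill the ring, we prove three bounds which hold up to the thermodynamic limit: the one-body density matrix decays no faster than a small power of the distance, the superfluid density is positive, and the charge gap closes. This establishes the superfluid phase of disordered one-dimensional bosons predicted by Giamarchi and Schulz. It covers the Lieb--Liniger gas with any coupling and any bounded potential at high density. The main tool is a Kosterlitz--Thouless estimate for random integer flows which needs no convexity, symmetry or translation invariance.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

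A central question about interacting bosons is whether they stay coherent over the whole sample. For trapped gases in the Gross--Pitaevskii regime, condensation was proved by Lieb and Seiringer \cite{LS}, and the optimal rate was obtained, for small scattering length, by Nam, Napi\'orkowski, Ricaud and Triay \cite{NNRT}. These proofs use the spectral gap of a one-body operator, which closes in the thermodynamic limit. In three dimensions, condensation of the homogeneous dilute gas in this limit has recently been proved in \cite{OA1,OA2}. Here we treat the inhomogeneous gas in one dimension, the borderline dimension for the ground state, where even a weak external potential can destroy coherence.

We consider $N$ bosons on the ring $\Lambda=\R/L\Z$, with the Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\big(-\partial_{x_j}^2+W(x_j)\big)+g\sum_{1\le j<k\le N}V(x_j-x_k)
\end{equation}
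on $L^2(\Lambda)^{\otimes_s N}$, where $g>0$. The interaction is either $V=\delta$, the Lieb--Liniger model \cite{LL}, or an even function $0\le V\in C_c(\R)$ with $V(0)>0$. We write $E_N$ for the ground state energy, $\Psi_N>0$ for the normalized ground state, and
\[
\gamma(x,y)=N\int_{\Lambda^{N-1}}\Psi_N(x,X)\Psi_N(y,X)\,\dd X
\]
for its one-body density matrix. We also let $E_N(\alpha)$ be the ground state energy when each $\partial_{x_j}$ is replaced by $\partial_{x_j}+i\alpha/L$. The superfluid density is the coefficient $\rho_s$ in $E_N(\alpha)-E_N\approx\rho_s\alpha^2/L$.

For $W=0$ one expects no condensation \cite{PS}, but a power law decay of $\gamma$ with an exponent which is small for small $g$ \cite{Hal}. Lenard \cite{Len} analysed the density matrix of impenetrable bosons. For the Lieb--Liniger model, Kozlowski \cite{Koz} derived its asymptotics from the Bethe ansatz, assuming the convergence of certain series.

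A general potential $W$ breaks integrability. In one dimension an arbitrarily weak random potential localizes all one-body states, so that the ideal gas is an insulator. The opposite limit $g=\infty$ is an insulator too: Seiringer and Warzel \cite{SW} showed that one-body localization then forces $\gamma$ to decay exponentially and $\rho_s$ to vanish. Giamarchi and Schulz \cite{GS} predicted that a superfluid phase lies between these two extremes; see also \cite{FWGF}. Condensation and superfluidity in a random potential were proved in \cite{SYZ,KMSY} in a Gross--Pitaevskii limit, where the coupling vanishes as $N\to\infty$. We know of no earlier proof that this phase exists at fixed coupling and density.

\subsection*{Main result}
We fix a chemical potential $\mu$ and constants $W_0,\kappa,\ell_0>0$, and assume that
\begin{equation}\label{eq:assumption}
0\le W\le W_0,\qquad \inf_{u\in H^1_0(I),\ \|u\|_{L^2}=1}\int_I\big(|u'|^2+W|u|^2\big)\le\mu-\kappa
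\end{equation}
for every interval $I\subset\Lambda$ of length $\ell_0$. With suitable $\kappa$ and $\ell_0$, this holds for all $0\le W\le W_0$ if $\mu>W_0$. For a periodic potential it holds as soon as $\mu$ is above the bottom of the one-body spectrum.

\begin{theorem}[Superfluidity in one dimension]\label{thm:main}
There are constants $c,C>0$, depending only on $V,\mu,W_0,\kappa,\ell_0$, with the following property. Let $0<g\le c$ and $L\ge C$, let $W$ satisfy \eqref{eq:assumption}, and let $N$ be any minimizer of $E_N-\mu N$. Then the density $\rho=N/L$ satisfies $c/g\le\rho\le C/g$. For any two intervals $I,I'$ of length $C$ with $\dist(I,I')\le cL$ we have
\begin{equation}\label{eq:main-gamma}
\int_I\int_{I'}\gamma(x,y)\,\dd x\,\dd y\ge c\rho\,\big(1+\dist(I,I')\big)^{-C\sqrt g}.
\end{equation}
Moreover,
\begin{equation}\label{eq:main-twist}
E_N(\alpha)-E_N\ge \frac{c\,\alpha^2}{L}\qquad\text{for }|\alpha|\le\pi,
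\end{equation}
and
\begin{equation}\label{eq:main-gap}
0\le E_{N+1}+E_{N-1}-2E_N\le\frac{C\log L}{L}.
\end{equation}
\end{theorem}

There is no upper bound on $L$, so the theorem applies in the thermodynamic limit. For a random potential it applies to every realization satisfying \eqref{eq:assumption}. Integrating \eqref{eq:main-gamma} shows that the largest eigenvalue of $\gamma$ is at least $cNL^{-C\sqrt g}$.

For $V=\delta$, measuring lengths in units of $\mu^{-1/2}$ replaces $(\mu,g,W)$ by $(1,g/\sqrt\mu,W/\mu)$. This gives the following.

\begin{corollary}[Lieb--Liniger gas at high density]
Let $V=\delta$, let $g>0$ be arbitrary and let $W\ge0$ be bounded. There are absolute constants $c,C>0$ such that, if $\mu\ge C(g^2+\|W\|_{L^\infty})$, $\sqrt\mu L\ge C$ and $N$ minimizes $E_N-\mu N$, then
\[
\|\gamma\|_{\rm op}\ge cN(\sqrt\mu L)^{-C(g^2/\mu)^{1/4}},\qquad E_N(\alpha)-E_N\ge \frac{c\sqrt\mu\,\alpha^2}{L}\quad\text{for }|\alpha|\le\pi .
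\]
\end{corollary}

The bounds exclude both a Bose glass and a Mott insulator, but they are not sharp. The expected exponent in \eqref{eq:main-gamma} is of order $g$, and the expected $\rho_s$ is of order $\rho$. We do not prove an upper bound on $\gamma$, and we only treat particle numbers which are selected by a chemical potential.

\subsection*{Proof strategy}
In imaginary time, the world lines of the particles form a conserved integer flow in two-dimensional space-time. The density matrix is the response to a source and a sink, and $E_N(\alpha)$ is governed by the fluctuations of the flow around the ring. The proof has two parts.

\begin{itemize}
\item We prove a general estimate for random integer flows on the square lattice (Theorem~\ref{thm:flow}). Its only hypothesis is a Peierls bound for the edges whose weight is not locally close to an exponential.
\item We cut a few short segments out of the world lines and condition on the rest. The ways of reconnecting the loose ends form a flow model of this kind. The Peierls bound follows from local estimates on the density.
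\end{itemize}

\subsubsection*{The general estimate}
A flow is the rotated gradient of a height function. For real heights, a source and a sink at distance $r$ can be inserted by adding a slowly varying angle function, at a cost of order $\log r$. This is the argument of Mermin and Wagner, in the two-sided form of Pfister \cite{Pfi}; see \cite{MP} for random surfaces with constraints. The obstacle is that our heights are integers.

We add noise to make the heights real. Their integrality is then felt only through a sparse set of \emph{charged} factors, which are periodic functions of the height. If such a factor is isolated, the height inside a surrounding annulus fluctuates enough to average it over a period. With high probability we can therefore replace it by a \emph{neutral} factor, without changing any partition function. We repeat this on growing scales until no charged factor is left in the region of interest.

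Neutralizing charges scale by scale is the idea behind Fr\"ohlich and Spencer's proof of the Kosterlitz--Thouless transition \cite{FS}. Their method, and its extension in \cite{OS}, uses complex translations and analytic weights. The approaches in \cite{Lam,AHPS,EL,DEG} use correlation inequalities. The weights coming from the Bose gas are random and correlated with the flow, so we use only real translations and positive decompositions of Edwards--Sokal type \cite{ES}. The sorting of defects by scale is a standard device; see e.g.\ \cite{DRS}.

\subsubsection*{The reduction}
Peierls bounds for the path measure of a Bose gas, and the rerouting of selected paths, are also the basis of the three-dimensional results \cite{OA1,OA2}. In particular, localization in Fock space and the removal of the interaction of tagged paths are used in \cite{OA2} for the same purpose as in our Section~\ref{sec:apriori}. The long-distance step of those works needs random routes which rarely intersect, and such routes do not exist in two-dimensional space-time.

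\bigskip

\noindent{\bf Organization of the paper.} Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:flow} contains the general estimate for flows. In Section~\ref{sec:apriori} we prove the a priori bounds on the ground state, and in Section~\ref{sec:red} we carry out the reduction and prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

We fix $R\ge1$ such that $V$ is supported in $[-R,R]$. The letters $c,C$ denote positive constants which may change from line to line. They are absolute in Section~\ref{sec:flow}, and may depend on $V,\mu,W_0,\kappa,\ell_0$ elsewhere.

\subsection{Fock space formalism}
On the bosonic Fock space over $L^2(\Lambda)$ we use the creation and annihilation operators $a^*(f),a(f)$, the second quantization $\dGamma(\varphi)=\sum_j\varphi(x_j)$, and $\cN(I)=\dGamma(\1_I)$. With $N$ as in Theorem~\ref{thm:main} and $\Psi=\Psi_N$, we set
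\[
\bH=\bigoplus_{k\ge0}(H_k-\mu k)-(E_N-\mu N),\qquad\text{so that}\quad \bH\ge0,\quad\bH\Psi=0.
\]

Let $\chi_1^2+\chi_2^2=1$ with real Lipschitz functions $\chi_i$. For every state $\Gamma$ there are localized states $\Gamma_1,\Gamma_2$ whose $k$-body density matrices are $\chi_i^{\otimes k}\Gamma^{(k)}\chi_i^{\otimes k}$; see \cite{Lew}. Let $\cE$ be the expectation of $\bigoplus_k(H_k-\mu k)+\dGamma(\varphi)$, with $\varphi$ bounded. By the IMS formula and $V\ge0$,
\begin{equation}\label{eq:IMS}
\cE(\Gamma_1)+\cE(\Gamma_2)\le\cE(\Gamma)+\big\langle\dGamma(|\chi_1'|^2+|\chi_2'|^2)\big\rangle_\Gamma .
\end{equation}

\subsection{Path measure}\label{sec:path}
Let $\fm$ be the Wiener measure on $\Lambda$ with generator $\partial_x^2$ and Lebesgue initial distribution. For a finite set $\omega=\{\omega_j\}$ of paths put
\[
U(\omega)=\sum_j\int\big(W(\omega_j(t))-\mu\big)\dd t+g\sum_{j<k}\int V(\omega_j(t)-\omega_k(t))\,\dd t .
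\]
Each integral runs over the times at which its paths are defined. For $V=\delta$ we define the last integral, on each time slab $[t,t+1]$ with $t\in\Z$, as the lower limit of the integrals with $(2\eps)^{-1}\1_{[-\eps,\eps]}$ as $\eps\to0$. Almost surely it is a local time. We write $U(\omega'|\omega)$ for the terms of $U(\omega\cup\{\omega'\})$ which involve the path $\omega'$.

A normalized Brownian bridge $\omega'$ of duration $\tau\in[1,7]$ has density at most $C(t^{-1/2}+(\tau-t)^{-1/2})$ at time $t$. Hence, using Fatou's lemma if $V=\delta$,
\begin{equation}\label{eq:bridge}
\E\int V(\omega'(t)-\omega''(t))\,\dd t\le C
\end{equation}
for all endpoints of the bridge and every fixed continuous path $\omega''$.

By the Feynman--Kac formula,
\begin{equation}\label{eq:P}
\bP(\dd\omega)=e^{2T'(E_N-\mu N)}\,\Psi(\omega(-T'))\,\Psi(\omega(T'))\,e^{-U(\omega)}\,\fm^{\otimes N}(\dd\omega)
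\end{equation}
is a probability measure on $N$ paths over $[-T',T']$, for any integer $T'$. We forget the labels of the paths. A configuration then consists of finite sets $X_t\subset\Lambda$ for integer $t$, bijections $X_t\to X_{t+1}$, and a bridge for each matched pair. The measure $\fm^{\otimes N}/N!$ is the product of $\dd x_1\cdots\dd x_k/k!$ for each set of $k$ points, counting measure for the bijections, and unnormalized bridge measures.

We use two consequences of this description. First, suppose that we cut out some segments and fix the remaining pieces. Then the reference measure for the segments is the sum, over all matchings of the loose ends, of products of bridge measures. Second, the same weights, on configurations in which one path starts or ends at an intermediate time, represent the insertion of $a^*$ or $a$ at that time.

\subsection{Sparse events}
A family of events $(B_i)$ is \emph{$\delta$-sparse} if
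\[
\bP\Big(\bigcap_{i\in A}B_i\Big)\le\delta^{|A|}\quad\text{for every finite set $A$ of indices}.
\]
The pigeonhole principle gives three rules, which we use without comment. If the indices split into $k$ classes, each of them $\delta$-sparse, then the family is $\delta^{1/k}$-sparse. The same holds after reindexing a $\delta$-sparse family by a map which is at most $k$ to one. The indexwise union of $k$ families which are $\delta$-sparse is $k\delta^{1/k}$-sparse.

\section{A general bound for random flows}\label{sec:flow}

Let $G$ be the nearest neighbour graph on the cylinder $(\Z/n\Z)\times\{-T,\dots,T\}$, with a fixed orientation of its edges. A flow is an integer function $J$ on the edges, and $\dv J(x)$ is its net outflow from the vertex $x$. Its winding is
\[
\fw(J)=\frac1n\sum_e h_eJ_e,
\]
where $h_e\in\{0,\pm1\}$ is the horizontal component of $e$. For summable weights $w_e:\Z\to[0,\infty)$ put
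\[
Z(q)=\sum_{\dv J=q}\ \prod_e w_e(J_e).
\]
A \emph{random flow model} is a random pair $(w,J)$ such that, given $w$ and $q=\dv J$, the flow $J$ has the law $\prod_ew_e(J_e)/Z(q)$. For an integer $M$, we call $e$ \emph{$M$-soft} if $w_e>0$ on $[J_e-M,J_e+M]$ and the slopes
\[
\log\frac{w_e(j+1)}{w_e(j)},\qquad J_e-M\le j<J_e+M,
\]
differ from each other by at most $1/M$.

\begin{theorem}[Kosterlitz--Thouless bound for random flows]\label{thm:flow}
There are absolute constants $\delta\in(0,1/8]$ and $c,C>0$ with the following property. Let $M,n\ge C$ and $T\ge Cn$. Consider a random flow model in which the events $\{e\text{ is not $M$-soft}\}$ are $\delta$-sparse.

{\rm(a)} Let $x,y$ be vertices at Euclidean distance $r\in[2,n/20]$, with second coordinates in $[-T/2,T/2]$. Then, with probability at least $3/4$,
\[
Z(q+\1_x-\1_y)\,Z(q-\1_x+\1_y)\ge\tfrac14\,r^{-C/M^2}Z(q)^2 .
\]

{\rm(b)} For $|\alpha|\le\pi$ we have $\E\big|\E[e^{i\alpha\fw(J)}\,|\,w,q]\big|\le e^{-c\alpha^2T/n}$.
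\end{theorem}

In the proof we first choose a large absolute constant $L_0$, then small constants $\delta$ and $c_0$, and finally the lower bound on $M$ and $n$. We put $\sigma=\lfloor c_0M\rfloor$.

\subsection{Reduction to real variables}
The faces are the unit squares of the cylinder, including one outer row at each end. We identify them with their centres, and $B(z,r)$ is a closed Euclidean disc. For a function $\chi$ on faces, $(\curl\chi)_e$ is its value to the left of $e$ minus its value to the right. If $\chi$ is constant on each outer row, then $\dv\curl\chi=0$.

Let $\Omega$ be the group of pairs $(\eta,\theta)$, where $\eta$ is a real function on edges, $\theta$ is an $\R/\Z$-valued function on faces, and $\eta\equiv\curl\theta$ modulo $1$. Let $\Omega_q$ be the subset where $\dv\eta=q$ and $\theta=0$ on the outer rows. Taking $\theta_v\in[0,1)$ and writing
\[
\eta=J+\curl\theta,
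\]
we identify $\Omega_q$ with the product of $\{\dv J=q\}$ and a unit cube, and give it the product of counting and Lebesgue measure. Translation by an element of $\Omega_{q'}$ maps $\Omega_q$ onto $\Omega_{q+q'}$ and preserves this measure. On $\Omega_q$ we have $\fw(\eta)=\fw(J)$.

A \emph{factor} supported in a disc is a non-negative function on $\Omega$ which depends only on the $\theta_v$ with $v$ in the disc and on the $\eta_e$ with both adjacent faces in the disc. We will keep two lists of factors. Those called \emph{neutral} are unchanged when a constant is added to $\theta$. Those called \emph{charged} are arbitrary. We consider weights on $\Omega$ of the form
\begin{equation}\label{eq:weights}
\varrho_s=\Phi(\eta)\prod(\text{charged factors})\prod(\text{neutral factors}),\qquad \Phi(\eta)=\prod_ee^{t_e\eta_e}p(\eta_e-a_e),
\end{equation}
where $p(u)$ is the probability density proportional to $(1-u^2/\sigma^2)_+^{100}$. The \emph{label} $s$ specifies the real numbers $a_e,t_e$ and the factors. With $d_e=1-|\eta_e-a_e|/\sigma$ we have, for $d_e>0$,
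\begin{equation}\label{eq:hessian}
|(\log p)''(\eta_e-a_e)|\le 200\,(\sigma d_e)^{-2}.
\end{equation}

At each stage $k=0,1,\dots$ we construct a family of weights \eqref{eq:weights} and a measure $\dd s$ on its labels. They depend on $w$ but not on $q$, and satisfy
\begin{equation}\label{eq:invariant}
Z(q')=\int\dd s\int_{\Omega_{q'}}\varrho_s\qquad\text{for every }q'.
\end{equation}
We also construct a random triple $(s_k,\eta^k,\theta^k)$ whose density on labels and $\Omega_q$, given $(w,q)$, is $\varrho_s/Z(q)$. The label $s_k$ determines all earlier labels, and $\fw(\eta^k)=\fw(J)$. The charged factors at stage $k$ are indexed by a set $D_k$ of faces.

\begin{lemma}[Initial decomposition]\label{lem:initial}
Stage $0$ can be constructed with no neutral factors, and with the charged factor of $v\in D_0$ supported in $B(v,1)$. The variables $\eta^0_e-a_e$ are independent with density $p$. Outside the outer rows, the events $\{v\in D_0\}$ are $L_0^{-24}$-sparse.
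\end{lemma}

\begin{proof}
Choose $\theta^0$ uniformly in the cube and put $\eta^0=J+\curl\theta^0$. Choose $a_e$ so that the $\eta^0_e-a_e$ have density $p$, independently of each other and of $(w,J,\theta^0)$. The weight is now $\prod_ew_e(J_e)p(\eta_e-a_e)$.

Let $t_e$ be the slope of $\log w_e$ at $\lfloor a_e\rfloor$, or $0$ if that slope is undefined. Put $b_v=\sum_et_e(\curl\1_v)_e$. The weight equals $\Phi(\eta)\prod_vF_v$, where
\[
F_v=e^{-b_v\theta_v}\prod_{e\text{ with left face }v}w_e(J_e)e^{-t_eJ_e}.
\]
Let $c_v$ be the infimum of $F_v$ on $\{\Phi>0\}\subset\Omega$. Write $F_v=c_v+(F_v-c_v)_+$ there and expand the product. The set $D_0$ consists of the faces for which the second term is chosen, and the constants $c_v$ are absorbed in $\dd s$. This gives \eqref{eq:invariant}. Given all other variables, the faces belong to $D_0$ independently, with probabilities $1-c_v/F_v$.

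Suppose that the four edges of $v$ are soft. Define $\tilde b_v$ like $b_v$, with the slopes taken at $J_e$. Then $|b_v-\tilde b_v|\le4/M$. If $|\tilde b_v|\le M^{-1/2}$, the oscillation of $\log F_v$ on $\{\Phi>0\}$ is at most $C(M^{-1/2}+\sigma/M)$, and so is $1-c_v/F_v$.

If $|\tilde b_v|>M^{-1/2}$, then adding $\pm M\curl\1_v$ to $J$, with the right sign, multiplies $\prod_ew_e(J_e)$ by at least $e^{\sqrt M-4}$. This can be done simultaneously for faces with no common edge, and it is injective for fixed signs. So this case occurs at $j$ given such faces with probability at most $(2e^{4-\sqrt M})^j$. The sparseness follows for small $\delta,c_0$ and large $M$.
\end{proof}

We write $d^k_e$ for the value of $d_e$ at $\eta^k$. The construction will guarantee
\begin{equation}\label{eq:d}
d_e^0/2\le d^k_e\le2d_e^0 .
\end{equation}

\subsection{Neutralization of one factor}
Fix a label. A \emph{ramp} of width $\ell\ge L_0$ is a real function $\chi$ on faces, together with a set $S$ of at most $200\ell^2$ edges, such that:
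\begin{itemize}
\item $\zeta=\curl\chi$ vanishes outside $S$ and $|\zeta_e|\le2/\ell$;
\item $\chi$ is constant on the support of each neutral factor;
\item $\chi$ is an integer constant on the support of each charged factor and on each outer row.
\end{itemize}
Translation by $t(\zeta,\chi)$ preserves the neutral factors for all real $t$. It preserves the charged factors for integer $t$.

We call $\eta$ \emph{regular} on $S$ if
\[
\min_{e\in S}d_e\ge\ell^{-1/2},\qquad\sum_{e\in S}d_e^{-2}\le C_*\ell^2 .
\]
By \eqref{eq:d}, if some $\eta^k$ is irregular on $S$, then $\min_Sd_e^0<2\ell^{-1/2}$ or $\sum_S(d^0_e)^{-2}>C_*\ell^2/4$. Call the latter event ${\rm Irr}(S)$. The $d_e^0$ are independent and $\bP(d_e^0<u)\le Cu^{101}$, so $(d^0_e)^{-2}$ has a finite moment of order $50$. We fix a large absolute constant $C_*$. For deterministic $S$, a union bound and the Marcinkiewicz--Zygmund inequality give
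\begin{equation}\label{eq:irr}
\bP({\rm Irr}(S))\le C\ell^{2-101/2}+C\ell^{-50}\le C\ell^{-48}.
\end{equation}

For a ramp, put $\beta(\eta)=\inf_{|t|\le1}\Phi(\eta+t\zeta)/\Phi(\eta)\in[0,1]$.

\begin{lemma}[Cost of a ramp]\label{lem:ramp}
Consider $j$ ramps with disjoint sets $S_1,\dots,S_j$. Under the probability measure proportional to $\varrho_s$ on $\Omega_q$,
\[
\E\prod_{i=1}^j\1(\eta\text{ is regular on }S_i)\,(1-\beta_i)\le(C\sigma^{-1/2})^j .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be regular for a ramp and put $f(t)=\log\Phi(\eta+t\zeta)$. For $|t|\le\sigma$, each $d_e$ with $e\in S$ changes by at most $2/\ell\le d_e/2$. Hence $|f''|\le C\sigma^{-2}$ on $[-\sigma,\sigma]$ by \eqref{eq:hessian}. If $|f'(0)|\le\sigma^{-1/2}$, then $1-\beta\le C\sigma^{-1/2}$.

Otherwise we call the ramp steep. Then $f(\pm\sigma)-f(0)\ge\sqrt\sigma-C$ for one of the signs. Since $\sigma$ is an integer, translation by $\pm\sigma(\zeta,\chi)$ preserves $\Omega_q$ and all factors. The changes of $\log\Phi$ add up for ramps with disjoint sets. So $i$ given ramps are all regular and steep with probability at most $(2e^{C-\sqrt\sigma})^i$. We conclude by expanding the product of the bounds $C\sigma^{-1/2}+\1(\text{regular and steep})$.
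\end{proof}

Now suppose that a ramp equals $1$ on the support of one charged factor $F$, and $0$ on the supports of the other charged factors and on the outer rows. Put
\[
m(\eta)=\inf_{0\le t\le1}\Big[\Phi(\eta+t\zeta)\,\1\Big(\min_{e\in S}d_e(\eta+t\zeta)\ge\tfrac12\ell^{-1/2}\Big)\Big],\qquad A(\eta)=\int_{-1}^0\frac{m(\eta+u\zeta)}{\Phi(\eta)}\,\dd u .
\]
The function $A$ takes values in $[0,1]$, depends only on $\eta$ on $S$, and satisfies $A\ge\beta$ if $\eta$ is regular on $S$.

We perform the following \emph{test}. Choose $u$ uniformly in $[-1,0]$ and accept with probability $m(\eta+u\zeta)/\Phi(\eta)$. On acceptance, translate the configuration by $(u+u')(\zeta,\chi)$, with $u'$ uniform in $[0,1]$. On rejection, do nothing.

\begin{lemma}[Neutralization]\label{lem:test}
On every $\Omega_{q'}$, the test splits $\varrho_s$ into two weights of the form \eqref{eq:weights}. On rejection, $F$ is replaced by $(1-A)F$. On acceptance it is replaced by the neutral factor $A\overline F$, where $\overline F(\eta,\theta)=\int_0^1F(\eta,\theta+t)\,\dd t$. The test preserves $\fw(\eta)$, and it changes $d_e$ only for $e\in S$, by at most $\ell^{-1/2}d_e$.
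\end{lemma}

\begin{proof}
Along the line $(\eta,\theta)+t(\zeta,\chi)$, the factor $F$ equals $F(\eta,\theta+t)$ and the other factors are constant. Apart from those, the accepted part has the following density at $(\eta,\theta)$:
\[
\int_0^1\dd u'\int_{-1}^0\dd u\ m(\eta-u'\zeta)\,F(\eta,\theta-u-u')=\Phi(\eta)A(\eta)\overline F(\eta,\theta).
\]
Here we used that $F(\eta,\theta+t)$ has period $1$. The claim for rejection is clear. We have $\fw(\zeta)=0$ because $\chi$ vanishes on the outer rows. Finally, acceptance requires $d_e\ge\ell^{-1/2}/2$ on $S$, and then $d_e$ changes by at most $2/(\sigma\ell)$.
\end{proof}

\subsection{Iteration over scales}
Define
\[
L_{k+1}=L_k^{3/2},\qquad R_k=L_k^{5/4}.
\]
We only use stages with $L_k\le n^{3/4}$, so none of the discs in the construction wraps around the cylinder. At stage $k$, the charged factor of $v\in D_k$ is supported in $B(v,L_k)$. Each neutral factor is supported in a disc $B(z,R_j)$ with $j<k$ and $z\in I_j$. Here $I_j\subset D_j$ is a set with mutual distances larger than $L_{j+1}$.

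\subsubsection*{Collapsing the neutral factors}
Let $P_j$ be the map of the continuous cylinder which is the identity outside the discs $B(z,L_{j+1}/2)$, $z\in I_j$. In each such disc it is radial, sends $B(z,2R_j)$ to $z$, and is affine in the radius on the remaining annulus. It moves points by at most $2R_j$, and its Lipschitz constant is at most $(1-4L_j^{-1/4})^{-1}$. Put $\pi_k=P_{k-1}\circ\dots\circ P_0$. For large $L_0$,
\begin{equation}\label{eq:pi}
{\rm Lip}(\pi_k)\le2,\qquad|\pi_k(v)-v|\le L_k/10 .
\end{equation}
Since $\pi_j$ maps $B(z,R_j)$ into $B(z,2R_j)$, the map $\pi_k$ is constant on the support of each neutral factor of stage $k$.

\subsubsection*{From stage $k$ to stage $k+1$}
Call $z\in D_k$ \emph{isolated} if its distance to the outer rows exceeds $L_{k+1}$, and no $v\in D_k$ satisfies $5L_k<|v-z|\le L_{k+1}$. By a fixed rule, choose a maximal set $I_k$ of isolated points with mutual distances larger than $5L_k$. These distances are then larger than $L_{k+1}$.

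For $z\in I_k$, merge the charged factors of $D_k\cap B(z,5L_k)$ into one factor, supported in $B(z,6L_k)$. Every isolated point takes part in such a merger. For $1\le i\le i_k=\lceil(\log L_k)/10\rceil$ define
\[
\ell_i=4^{i+1}L_k,\qquad\chi_i(v)=\min\big\{1,\big(3-|\pi_k(v)-z|/\ell_i\big)_+\big\}.
\]
Let $S_i$ be the set of edges with both faces in $B(z,4\ell_i)\setminus B(z,\ell_i)$. By \eqref{eq:pi}, $\chi_i$ is a ramp of width $\ell_i$, equal to $1$ on $B(z,\ell_i)$ and to $0$ outside $B(z,4\ell_i)\subset B(z,R_k)$. The sets $S_i$, for all $z$ and $i$, are disjoint.

Apply the test with $\chi_1,\chi_2,\dots$ until one is accepted. After $i$ rejections the charged factor is supported in $B(z,\ell_{i+1})$, so the next test is admissible. If a test is accepted, we get a neutral factor supported in $B(z,R_k)$, and we delete the merged points from $D_k$. If all $i_k$ tests are rejected, we say that $z$ \emph{fails}, and we replace the merged points by $z$. This defines $D_{k+1}\subset D_k$.

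A failure is \emph{regular} if $\eta^k$ is regular on all the sets $S_i$ of $z$. We record in the label the outcomes of the tests and the type of each failure. The indicator of the type depends only on $\eta$ in $B(z,R_k)$, and we include it in the charged factor of $z$.

By Lemma~\ref{lem:test}, the form \eqref{eq:weights} and the identity \eqref{eq:invariant} are preserved. Each $d_e$ changes at most once per stage, by a relative amount at most $L_k^{-1/2}$. This proves \eqref{eq:d}. Rejections do not move the configuration, so Lemma~\ref{lem:ramp} gives, for large $\sigma$ and any $j$ points,
\begin{equation}\label{eq:fail}
\bP(\text{all $j$ points fail regularly at stage }k\,|\,w,q,s_k)\le(C\sigma^{-1/2})^{i_kj}\le L_k^{-40j}.
\end{equation}

\begin{lemma}[Charged factors die out]\label{lem:die}
Let $v_1,\dots,v_j$ be faces at distance larger than $5L_k$ from each other and from the outer rows. Then $\bP(v_1,\dots,v_j\in D_k)\le L_k^{-8j}$.
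\end{lemma}

\begin{proof}
Let $v\in D_{k+1}$ be at distance larger than $L_{k+1}$ from the outer rows. Either $v$ failed at stage $k$, or $v,v'\in D_k$ for some $v'$ with $5L_k<|v-v'|\le L_{k+1}$. Iterating this alternative, we associate to each $v_i\in D_k$ a binary tree. Its leaves are of three types: points of $D_0$, regular failures, and irregular failures. Give a leaf the weight $L_0^{-24}$ in the first case, and $L_l^{-40}$ if it is a failure at stage $l$.

By induction, the tree of a point $v\in D_l$ lies in $B(v,2L_l)$, together with the discs used in its failures. So different leaves of the $j$ trees occupy disjoint regions.

Fix the $j$ trees, with the positions and types of their leaves. For each type, the probability that all leaves of this type occur is at most the product of their weights. For the first type this is Lemma~\ref{lem:initial}. For the second it follows from \eqref{eq:fail} by successive conditioning. For the third it follows from \eqref{eq:irr} and the independence of the $d_e^0$. Taking the geometric mean of the three bounds, the probability that all leaves occur is at most the product of the cube roots of all weights.

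Let $u_k$ bound the sum of these products over the trees with a given root at stage $k$. We may take $u_0=L_0^{-8}$ and
\[
u_{k+1}=9L_{k+1}^2u_k^2+2L_k^{-40/3}.
\]
If $u_k\le L_k^{-8}$, then $u_{k+1}\le11L_k^{-13}\le L_{k+1}^{-8}$.
\end{proof}

\subsection{Conclusion of the general bound}

\begin{proof}[Proof of Theorem \ref{thm:flow}{\rm(a)}]
Let $K\ge0$ be the first stage with $L_K\ge r^{1/2}$. Then $K=0$ or $L_K\le r^{3/4}$, so each charged factor is supported within distance $r$ of its face. Call the label $s_K$ \emph{good} if $D_K$ does not meet $B(x,5r)$ and, for each $k<K$, no point of $D_k$ is within distance $L_{k+1}$ of $\{x,y\}$. By Lemma~\ref{lem:die}, this fails with probability at most
\[
Cr^2L_K^{-8}+C\sum_kL_{k+1}^2L_k^{-8}\le CL_0^{-4}\le\frac1{16}.
\]

For a good label and every point $z$ of the continuous cylinder,
\begin{equation}\label{eq:pi-near}
|\pi_K(z)-z|\le d/10,\qquad\text{where }d=\dist(z,\{x,y\}).
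\end{equation}
Indeed, suppose that this holds for $\pi_k$. Then $P_k$ moves $\pi_k(z)$ only if $L_{k+1}/2\le11d/10$, and in that case by at most $2R_k\le5dL_k^{-1/4}$. These amounts sum to less than $d/10$.

Take a smooth $\R/\Z$-valued function $\Theta$ on the complement of $\{x,y\}$ which winds once around $x$ and once, oppositely, around $y$. By scaling a fixed model we can arrange that $\Theta=0$ outside $B(x,2r)$ and $|\nabla\Theta|\le C/\dist(\cdot,\{x,y\})$. Let $\psi=\Theta\circ\pi_K$, and let $\xi_e$ be the real increment of $\psi$ along the segment from the right to the left face of $e$.

By \eqref{eq:pi-near}, $\psi$ has the same winding numbers as $\Theta$ and vanishes outside $B(x,3r)$. With the right orientation, $(\xi,\psi)\in\Omega_{\1_x-\1_y}$. Moreover,
\[
|\xi_e|\le\bar\xi_e:=\frac{C\,\1(e\subset B(x,4r))}{1+\dist(e,\{x,y\})} .
\]
Translation by $\pm(\xi,\psi)$ preserves all factors, because $\psi$ vanishes on the charged discs and is constant on the neutral ones. Thus \eqref{eq:invariant} gives
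\begin{equation}\label{eq:shift}
\frac{Z(q\pm(\1_x-\1_y))}{Z(q)}\ge\E\Big[\1(s_K\text{ is good})\frac{\Phi(\eta^K\pm\xi)}{\Phi(\eta^K)}\,\Big|\,w,q\Big].
\end{equation}

By a union bound and Markov's inequality, with probability at least $15/16$ we have
\[
d^0_e\ge4\bar\xi_e/\sigma\quad\text{for all }e,\qquad\sum_e\bar\xi_e^{\,2}(d_e^0)^{-2}\le C\log r .
\]
If this holds and the label is good, then \eqref{eq:hessian} and \eqref{eq:d} imply
\[
\Phi(\eta^K+\xi)\,\Phi(\eta^K-\xi)\ge r^{-C/\sigma^2}\,\Phi(\eta^K)^2 .
\]
The two events occur together with probability at least $7/8$. So, with probability at least $3/4$, their joint conditional probability given $(w,q)$ is at least $1/2$. The claim follows from \eqref{eq:shift} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}{\rm(b)}]
Let $K$ be the first stage with $L_K\ge n^{1/2}$, so that $L_K\le n^{3/4}$. Choose $j\ge T/(4n)$ horizontal bands of height $3n$, at distance at least $n$ from each other and from the outer rows.

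Suppose that a band contains no point of $D_K$. Take the function of the second coordinate which increases linearly from $0$ to $1$ across the middle third of the band and is constant above and below it. Its composition with $\pi_K$ is a ramp of width $n$, where $S$ is the set of edges of the band. It satisfies $\fw(\zeta)=1$.

For each such band choose $u\in\{-1,0\}$ uniformly, and accept the band with probability
\[
\frac{\min\{\Phi(\eta^K+u\zeta),\Phi(\eta^K+(u+1)\zeta)\}}{\Phi(\eta^K)}\ge\beta(\eta^K).
\]
By Lemma~\ref{lem:die}, \eqref{eq:irr} and Lemma~\ref{lem:ramp}, the events that a band is not accepted are $\frac12$-sparse when $n$ and $\sigma$ are large.

Condition on $w,q,s_K$, on the set $\mathcal A$ of accepted bands, and on the configuration $(\eta^K,\theta^K)+\sum_{i\in\mathcal A}u_i(\zeta_i,\chi_i)$. The factors do not depend on $(u_i)_{i\in\mathcal A}$, and the dependence of $\Phi(\eta^K)$ on these variables is cancelled by the acceptance probabilities. So they are independent and uniform, and $\fw(J)$ equals a constant minus $\sum_{i\in\mathcal A}u_i$.

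With $z=\cos(\alpha/2)$, the left side of (b) is therefore at most
\[
\E z^{|\mathcal A|}=\E\prod_{i=1}^j\big(z+(1-z)\1(i\notin\mathcal A)\big)\le\Big(\frac{1+z}2\Big)^j\le e^{-c\alpha^2T/n}.\qedhere
\]
\end{proof}

\section{A priori estimates}\label{sec:apriori}

We return to the Bose gas. From now on $g$ is small and $L$ is large.

\subsection{Local density}
Put $\ell_1=\ell_0+R+1$.

\begin{lemma}[Local density]\label{lem:density}
Let $|\varphi|\le\kappa/2$. In every ground state of $\bH+\dGamma(\varphi)$, and for every interval $I$ of length $2\ell_1$, we have $c/g\le\langle\cN(I)\rangle\le C/g$.
\end{lemma}

\begin{proof}
Let $Q$ be an interval with length in $[1/2,1]$. For every $A\ge1$, the kinetic energy in $Q$ plus the interaction of the particles in $Q$ is at least
\begin{equation}\label{eq:stable}
A\,\cN(Q)-C_A/g .
\end{equation}
For continuous $V$, divide $Q$ into a bounded number of intervals within which $V\ge V(0)/2$. Then $k$ particles in one of them have energy at least $cgk(k-1)$, which gives \eqref{eq:stable}.

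For $V=\delta$, divide $Q$ into intervals $Q'$ of length $s\in[g/(8A),g/(4A)]$. For $y\in Q'$,
\[
\int_{Q'}|u'|^2+g|u(y)|^2\ge\frac g{2s}\int_{Q'}|u|^2 .
\]
If $Q'$ contains $k\ge2$ particles, apply this to each of them, with $y$ the position of the next one in a cyclic order of the labels. Each pair is used at most twice, so the energy is at least $Ak$. For all $k$ it is thus at least $A(k-1)$, and \eqref{eq:stable} follows. In particular, ground states on Fock space exist.

\subsubsection*{Upper bound}
Let $\Gamma$ be a ground state. Let $\nu$ be the maximum of $\langle\cN(Q)\rangle_\Gamma$ over unit intervals, attained at an interval $Q$ with centre $x_0$. Apply \eqref{eq:IMS} with $\chi_2=\frac12e^{-|x-x_0|}$. Since $\cE(\Gamma_1)\ge\cE(\Gamma)$, we get $\cE(\Gamma_2)\le C\nu$. In the state $\Gamma_2$ we have $\langle\cN(\Lambda)\rangle\le C\nu$ and $\langle\cN(Q)\rangle\ge c\nu$. So \eqref{eq:stable} gives $\cE(\Gamma_2)\ge(cA-C)\nu-C_A/g$. Choosing $A$ large, we obtain $\nu\le C/g$.

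\subsubsection*{Lower bound}
Let $I_0$ be the interval of length $\ell_0$ in the middle of $I$. Apply \eqref{eq:IMS} with $\chi_1=0$ within distance $R$ of $I_0$ and $\chi_1=1$ outside $I$. Since $\cE(\Gamma_2)\ge-C\langle\cN(I)\rangle_\Gamma$, we get $\cE(\Gamma_1)\le\cE(\Gamma)+C\langle\cN(I)\rangle_\Gamma$.

Add to $\Gamma_1$ a number $k$ of particles in the minimizer $u$ of \eqref{eq:assumption} on $I_0$. They do not interact with the other particles, and $\|u\|_{L^\infty}\le C$. Hence
\[
\cE(\Gamma)\le\cE(\Gamma_1)-\kappa k/2+Cgk^2 .
\]
Taking $k=\lfloor c/g\rfloor$ finishes the proof.
\end{proof}

For $\varphi=0$ we obtain the bounds on $\rho$ in Theorem~\ref{thm:main}. Next we integrate the Feynman--Hellmann formula for $\bH\pm t\,\dGamma(\varphi)$ over $t\in[0,1]$. Fix a partition of $\Lambda$ into intervals $Q$ with lengths in $[1/2,1]$, and put $\|\varphi\|_*=\sum_Q\sup_Q|\varphi|$. Then
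\begin{equation}\label{eq:op}
\bH-\dGamma(\varphi)\ge-\frac Cg\|\varphi\|_*,\qquad\bH+\frac\kappa2\sum_{i=1}^k\cN(I_i)\ge\frac{ck}g,
\end{equation}
for $0\le\varphi\le\kappa/2$ and for disjoint intervals $I_i$ of length $2\ell_1$.

If $\varphi$ is small and $|\varphi'|\le\varphi$, then
\begin{equation}\label{eq:davies}
\|e^{\dGamma(\varphi)}e^{-\bH}\|_{\rm op}\le e^{C\|\varphi\|_*/g}.
\end{equation}
This follows by Davies' method \cite{Dav}: by \eqref{eq:op}, the vector $\psi_t=e^{t\dGamma(\varphi)}e^{-t\bH}\psi$ satisfies
\[
\partial_t\|\psi_t\|^2=-2\big\langle\psi_t,\big(\bH-\dGamma(\varphi+t^2|\varphi'|^2)\big)\psi_t\big\rangle\le\frac Cg\|\varphi\|_*\|\psi_t\|^2,\qquad 0<t\le1 .
\]

\subsection{Peierls bound for world lines}
Choose $\ell\in[R+3,2R+6]$ such that $n=L/\ell$ is an even integer. Given $D\ge3\ell$ and $i\in\Z/n\Z$, let $I_i^0\subset I_i^-\subset I_i\subset I_i^+$ be the intervals with centre $i\ell$ and radii
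\[
\ell_1,\qquad\ell_1+D,\qquad\ell_1+D+1,\qquad\ell_1+D+1+R .
\]
For integer $t$, we call the window $(i,t)$ \emph{fine} if, during the time interval $[t-1,t+6]$, at least $c_1/g$ paths stay in $I_i^-$ and at most $C_1/g$ paths visit $I_i^+$.

\begin{lemma}[Most windows are fine]\label{lem:fine}
There are constants $D,c_1,C_1,c>0$ such that, under $\bP$, the events $\{(i,t)\text{ is not fine}\}$ are $e^{-c/g}$-sparse.
\end{lemma}

\begin{proof}
By splitting into boundedly many classes, it suffices to consider a set of $k$ windows of the following kind. Their time intervals are either equal or at distance at least $2$, and the intervals $I_i^+$ of simultaneous windows are disjoint.

\subsubsection*{An exponential moment bound}
Let $A$ be the set of centres of the windows with a given time interval, and put $\psi_x=e^{-|\cdot-x|}$. Let $\fm_{u,v}$ be the unnormalized bridge measure on that time interval. Suppose that a function $f\ge0$ of one path satisfies
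\begin{equation}\label{eq:kernel}
e^{7\mu}\int(e^f-1)\,\dd\fm_{u,v}\le\eps\sum_{x\in A}\psi_x(u)\psi_x(v)
\end{equation}
with $\eps$ small. Let $T_f$ be the operator obtained by inserting $\prod_je^{f(\omega_j)}$ in the Feynman--Kac formula for $e^{-7\bH}$.

Expand $\prod_j(1+(e^{f(\omega_j)}-1))$. For the paths which carry a factor $e^f-1$, drop $W$ and all their interactions. For non-negative wave functions $\Phi,\Phi'$ this gives
\[
\langle\Phi',T_f\Phi\rangle\le\sum_{l\ge0}\frac{\eps^l}{l!}\sum_{x_1,\dots,x_l\in A}\big\langle a(\psi_{x_1})\cdots a(\psi_{x_l})\Phi',\,e^{-7\bH}a(\psi_{x_1})\cdots a(\psi_{x_l})\Phi\big\rangle .
\]
We use $\bH\ge0$ and the Cauchy--Schwarz inequality. The operator $B=\eps\sum_x|\psi_x\rangle\langle\psi_x|$ is bounded by the multiplication operator $\varphi=2\eps\sum_x\psi_x$, and therefore
\[
\sum_{l\ge0}\frac{\eps^l}{l!}\sum_{x_1,\dots,x_l}\|a(\psi_{x_1})\cdots a(\psi_{x_l})\Phi\|^2=\langle\Phi,(1+B)^{\otimes N}\Phi\rangle\le\langle\Phi,e^{\dGamma(\varphi)}\Phi\rangle .
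\]
By \eqref{eq:davies}, $\|e^{-\bH}T_fe^{-\bH}\|_{\rm op}\le e^{C\eps|A|/g}$. Multiplying these bounds over the time intervals, we obtain
\begin{equation}\label{eq:moment}
\E\exp\Big(\sum_{\text{time intervals}}\ \sum_jf(\omega_j)\Big)\le e^{C\eps k/g},
\end{equation}
where $C$ does not depend on $D$.

\subsubsection*{Too few paths}
Let $Y$ be the total time spent by all paths in the intervals $I_i^0$ during the respective windows. The second bound in \eqref{eq:op} gives $\E e^{-\kappa Y/2}\le e^{-7ck/g}$. We fix $c_1$ small. Then the probability that each $I_i^0$ is visited by fewer than $2c_1/g$ paths is at most $e^{-ck/g}$.

\subsubsection*{Long paths}
Let $\diam\omega$ be the diameter of the lift of the path $\omega$ to $\R$. If $\omega$ goes from $u$ to $v$ and comes within distance $\ell_1$ of $x$, then
\[
1\le C\psi_x(u)\psi_x(v)\,e^{2\diam\omega}.
\]
Let $f(\omega)$ be the number of the intervals $I_i^0$ visited by $\omega$ if $\diam\omega>D$, and $0$ otherwise. We have $e^f-1\le fe^{C(1+\diam\omega)}$. Since $\diam\omega$ has Gaussian tails under $\fm_{u,v}$, uniformly in $u,v$, the bound \eqref{eq:kernel} holds with $\eps\to0$ as $D\to\infty$. We fix $D$ large. By \eqref{eq:moment}, the probability that each $I_i^0$ is visited by more than $c_1/g$ paths which leave $I_i^-$ is at most $e^{-c_1k/(2g)}$.

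\subsubsection*{Too many paths}
Let $f(\omega)$ be a small constant times the number of the intervals $I_i^+$ visited by $\omega$. Then \eqref{eq:kernel} holds for the same reason. For large $C_1$, \eqref{eq:moment} shows that the probability that each $I_i^+$ is visited by more than $C_1/g$ paths is at most $e^{-k/g}$.

A window which is not fine has one of these three defects.
\end{proof}

\section{Reduction to a flow model}\label{sec:red}

Let $G$ be the cylinder of Section~\ref{sec:flow}, with $n=L/\ell$ and $T\ge Cn$. We use the measure \eqref{eq:P} with $T'=T+10$. For a small constant $\eps>0$, to be fixed below, put
\[
\lambda=\eps g^{-1/2}.
\]
Until it is fixed, the constants $c,C$ do not depend on $\eps$.

\subsection{Construction of the marked segments}
A vertex $(i,j)$ of $G$ is a \emph{source} if $i+j$ is even and a \emph{sink} otherwise. We place a source in column $i$ at time $j$, and a sink in column $i$ at time $j+4$. Each edge is oriented from its source to its sink. It then points forward in time and has duration $3$, $4$ or $5$.

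The \emph{bricks} are the space-time rectangles
\[
[i\ell-1,(i+1)\ell+1]\times[t,t+1],\qquad i+t\text{ even}.
\]
Distinct bricks in the same time slab are more than $R$ apart.

At each intermediate integer time we assign a column to every edge. An edge with source $(i,j)$ moves to column $i+1$ in its first time slab, or to column $i-1$ in its second time slab, if its sink lies there. It makes no other move. Thus each step of the edge lies in one brick, and we call these the bricks of the edge.

At a given integer time, a column $i$ holds at most one vertex and $24$ edges in transit. We give them disjoint intervals of length $h=1/25$ in $[i\ell-\frac12,i\ell+\frac12]$, called \emph{cores}. The core of a vertex $x$ is denoted by $C_x$. A path \emph{follows} the edge $e$ if it passes through all cores of $e$, including those of its endpoints, at the corresponding times, and stays in the bricks of $e$ in between.

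If one path follows two distinct edges, then their closed time intervals are disjoint. Otherwise the edges would have the same core at a common time, so they would share their source or their sink. At the adjacent intermediate time their cores would then be different.

Let $\pi_e$ be the law of the following random segment: choose independent uniform points in the cores of $e$, and join them by bridges conditioned to stay in the bricks. The conditioning events have probability at least $c$, so $f_e=\dd\pi_e/\dd\fm\le C$. Given the paths, we \emph{mark} each segment which follows an edge $e$ with probability $\lambda gf_e$, independently. Let $N_e$ be the number of marked segments on $e$.

\begin{lemma}[Enough marked segments]\label{lem:marked}
The events $\{N_e<\eps\lambda$ and the window of the source of $e$ is fine$\}$ are $C\eps^c$-sparse.
\end{lemma}

\begin{proof}
It suffices to consider edges with sources $(i,t)$ for which the rectangles $I_i^+\times[t-1,t+6]$ are disjoint. For each of them, consider the paths which stay in $I_i$ during $[t-1,t+6]$. Condition on the whole path configuration except the interiors of these pieces. Different rectangles are then independent. In one rectangle the pieces are bridges $\omega_j$, confined to $I_i$ and weighted by $e^{-U}$. It remains to bound the conditional probability for one edge $e$ by $C\eps$.

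Let $m_j\in\{0,1\}$ indicate whether $\omega_j$ is marked on $e$. Let $u_j^m$ be the expectation of $e^{-U(\omega'|\text{the other paths})}$ over a free normalized bridge $\omega'$ with the endpoints of $\omega_j$, restricted to the event that $\omega'$ stays in $I_i$ and receives the mark $m$. Given all other paths and marks, the odds of $m_j=1$ are $u_j^1:u_j^0$. Therefore
\begin{equation}\label{eq:balance}
\E\Big[\1(N_e<\eps\lambda)\sum_{j:\,m_j=0}u_j^1\Big]=\E\Big[\1(N_e<\eps\lambda+1)\sum_{j:\,m_j=1}u_j^0\Big]\le e^{7\mu}(\eps\lambda+1).
\end{equation}

Suppose that the window is fine and that $\omega_j$ stays in $I_i^-$. The measure defining $u_j^1$ is at least $c\lambda g$ times the following probability law: sample a segment from $\pi_e$ and join it to the two endpoints by bridges conditioned to stay in $I_i$. Under this law, $U(\omega'|\text{the other paths})$ has mean at most $C+Cg\cdot C_1/g$, by \eqref{eq:bridge}. Jensen's inequality gives $u_j^1\ge c\lambda g$.

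If moreover $N_e<\eps\lambda$, then at least $c_1/(2g)$ such paths are unmarked. The sum on the left side of \eqref{eq:balance} is then at least $c\lambda$, and the claim follows.
\end{proof}

\subsection{The conditional flow}
We now reveal information in three steps, until only a flow with product weights is left.

\subsubsection*{The background}
Reveal the set $b$ of pieces which remain when the marked segments are cut out. The loose ends of these pieces lie in the cores of the vertices. Since a path never follows two overlapping edges, the probability that the segments inside $b$ stay unmarked is a function of $b$ alone.

By Section~\ref{sec:path}, the conditional weight of the marked segments is a sum over the matchings of the loose ends along edges. A segment from $u$ to $v$ on $e$ contributes
\[
\lambda gh^{-2}\,e^{-U(\omega|b)}\,\pi_e(\dd\omega\,|\,u,v).
\]
There is one further factor, for the interaction among the marked segments.

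\subsubsection*{Removing the dependence on the endpoints}
Call an edge \emph{good} if, for each of its bricks, at most $C_1/g$ pieces of $b$ come within distance $R$ of the brick during its time slab. For a step of a good edge from $u$ to $v$, let $k(u,v)$ be the mean of $e^{-U(\omega|b)}$ over the conditioned bridge. By \eqref{eq:bridge} and Jensen's inequality, $c_*\le k(u,v)\le e^\mu$ with a constant $c_*>0$.

Declare each marked segment on a good edge \emph{active}, independently, with probability $\prod_{\text{steps}}c_*/k(u,v)\ge c$. Reveal all other marked segments. Apart from the interaction among marked segments, an active segment on $e$ now has the total weight
\[
z_e=\lambda gh^{-2}c_*^{\,\text{duration of }e},
\]
whatever its endpoints are. Its positions at the intermediate integer times are uniform in the cores. Given these, its steps are independent, and each has density at most $C$ with respect to a free bridge.

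\subsubsection*{Removing the remaining interaction}
Fix the positions of the active segments at integer times and integrate out their steps. The interaction among marked segments produces one factor $S_B\in[0,1]$ for each brick $B$. It depends only on the marked segments which pass through $B$.

Call $B$ \emph{calm} if the sources of the edges through $B$ carry at most $C_2\lambda$ loose ends of $b$ in total, where $C_2$ is a large constant. If at most $C_2\lambda+1$ marked segments pass through $B$, then \eqref{eq:bridge} gives
\begin{equation}\label{eq:SB}
S_B\ge1-Cg(C_2\lambda+1)^2\ge1-C_3\eps^2 .
\end{equation}
Here the interaction between two revealed segments is not included in $S_B$, since it is already fixed.

Declare each calm brick \emph{open} with probability $(1-C_3\eps^2)/S_B$, independently. All other bricks are \emph{closed}. Reveal which bricks are open. For every active segment which meets a closed brick, reveal its positions at all integer times. The factor of an open brick is now the constant $1-C_3\eps^2$, and the factor of a closed brick depends only on revealed data.

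\medskip

Let $\cY$ denote everything that has been revealed. Call an edge \emph{free} if it is good and all its bricks are open. Let $J_e$ be the number of unrevealed segments on $e$, and let $s_x$ be the number of loose ends at the vertex $x$ which are not used by a revealed segment. Then $q=\dv J$ equals $s_x$ at sources and $-s_x$ at sinks, so it is determined by $\cY$.

There are $\prod_xs_x!/\prod_eJ_e!$ matchings of these loose ends with a given flow $J$. Hence, given $\cY$, the flow has the law $\prod_ew_e(J_e)/Z(q)$, where
\begin{equation}\label{eq:w}
w_e(j)=\begin{cases}\1(j\ge0)\,z_e^j/j!&\text{if $e$ is free},\\ \1(j=0)&\text{otherwise}.\end{cases}
\end{equation}
In particular, $(w,J)$ is a random flow model.

\begin{lemma}[Softness]\label{lem:soft}
Let $\delta$ be as in Theorem~\ref{thm:flow}. We can fix $\eps$ such that, for small $g$, there is an integer $M\ge cg^{-1/4}$ for which the events $\{J_e<3M^2\}$ are $\delta$-sparse. Every edge with $J_e\ge3M^2$ is $M$-soft.
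\end{lemma}

\begin{proof}
Let $c_2$ be half of the lower bound on the activation probability, and put $M=\lfloor(c_2\eps\lambda/3)^{1/2}\rfloor$. If $J_e<3M^2$, then one of the following events occurs.
\begin{itemize}
\item The window of the source of $e$, or of an edge sharing a brick with $e$, is not fine.
\item These windows are fine, so that $e$ is good, but $N_e<\eps\lambda$.
\item These windows are fine, but a brick of $e$ is not calm.
\item The edge is good and $N_e\ge\eps\lambda$, but fewer than $c_2\eps\lambda$ of its segments are active.
\item A calm brick of $e$ is closed.
\end{itemize}
The first two families are controlled by Lemmas~\ref{lem:fine} and~\ref{lem:marked}. For the third, condition on the paths. The numbers of marked segments at sources with fine windows are then independent sums of Bernoulli variables, with means at most $C\lambda$. For large $C_2$, Chernoff's bound shows that this family is $e^{-c\lambda}$-sparse. In the same way, the fourth is $e^{-c\eps\lambda}$-sparse. The fifth is $C\eps^c$-sparse by \eqref{eq:SB}. We choose first $\eps$ and then $g$ small.

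If $J_e\ge3M^2$, then $e$ is free. Its slopes are $\log z_e-\log(j+1)$, and on the relevant range they differ by at most $2M/(3M^2-M)\le1/M$.
\end{proof}

Thus Theorem~\ref{thm:flow} applies, with $M^{-2}\le C\sqrt g$.

\subsection{Conclusion of the main theorem}

\subsubsection*{Green functions}
Let $x$ be a source and $y$ a sink as in Theorem~\ref{thm:flow}(a), placed at times $t_x\le t_y$. Put $t=t_y-t_x$ and
\[
G_+=\langle\Psi,a(\1_{C_y})e^{-t\bH}a^*(\1_{C_x})\Psi\rangle,\qquad G_-=\langle\Psi,a^*(\1_{C_y})e^{-t\bH}a(\1_{C_x})\Psi\rangle .
\]
With $Z_\pm=Z(q\pm(\1_x-\1_y))$, we claim that
\begin{equation}\label{eq:G}
G_-\ge\E\Big[\1(s_x,s_y\ge1)\frac{Z_-}{Z(q)}\Big],\qquad G_+\ge\frac c{(\lambda g)^2}\,\E\Big[s_xs_y\frac{Z_+}{Z(q)}\Big].
\end{equation}

The quantity $G_-$ is the total weight of the configurations in which a path ends in $C_x$ at time $t_x$ and a path starts in $C_y$ at time $t_y$. Apply the same marking and the same decompositions to these configurations, and count the two special points among the loose ends of $b$. Keep the terms in which no marked segment ends or starts at a special point. They are obtained from data $\cY$ as before by leaving one of the $s_x$ loose ends at $x$ and one of the $s_y$ loose ends at $y$ unmatched. All weights attached to $\cY$ are unchanged. In the count of matchings, $s_x!\,s_y!\,Z(q)$ is replaced by $s_xs_y\,(s_x-1)!\,(s_y-1)!\,Z_-$. This proves the first bound.

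For $G_+$, a path starts in $C_x$ and a path ends in $C_y$. We mark the first segment of the former and the last segment of the latter with probability $cf_e\le1$ instead of $\lambda gf_e$. These two segments are distinct, since $x$ and $y$ are not adjacent. Keep only the terms in which both are active and unrevealed. These terms are obtained from data $\cY$ by adding one new loose end in $C_x$ and one in $C_y$. A calm brick then contains at most $C_2\lambda+1$ marked segments, so \eqref{eq:SB} still holds and all discarded terms are non-negative. The two new points are integrated over their cores, so $s_x!\,s_y!\,Z(q)$ is replaced by
\[
\Big(\frac{ch}{\lambda g}\Big)^2(s_x+1)!\,(s_y+1)!\,Z_+ .
\]
This proves the second bound.

By Lemma~\ref{lem:soft}, we have $s_x,s_y\ge3M^2\ge c\lambda$ with probability at least $1-2\delta\ge3/4$. Combining \eqref{eq:G} with Theorem~\ref{thm:flow}(a) and the Cauchy--Schwarz inequality, we obtain
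\begin{equation}\label{eq:GG}
\sqrt{G_+G_-}\ge\frac cg\,r^{-C\sqrt g},
\end{equation}
where $r$ is the distance between the vertices $x$ and $y$.

\subsubsection*{Density matrix}
Choose an even column $i$ whose cores lie in $I$ and an odd column $i'$ whose cores lie in $I'$. The source $x=(i,0)$ and the sink $y=(i',-4)$ are both placed at time $0$. Their distance satisfies $4\le r\le C(1+\dist(I,I'))\le n/20$. Their cores are disjoint, so
\[
G_+=G_-=\int_{C_x}\int_{C_y}\gamma .
\]
Since $\gamma\ge0$ pointwise and $\rho\le C/g$, the bound \eqref{eq:main-gamma} follows from \eqref{eq:GG}.

\subsubsection*{Charge gap}
Take $x=(0,0)$ and $y=(1,j)$ with an even $j\in[n/40,n/30]$, so that $t\ge cL$. Put $\Delta_\pm=E_{N\pm1}-E_N\mp\mu\ge0$. By the spectral theorem and Lemma~\ref{lem:density}, $G_\pm\le Cg^{-1}e^{-t\Delta_\pm}$. Comparison with \eqref{eq:GG} gives $\Delta_++\Delta_-\le C(\log L)/L$, which is \eqref{eq:main-gap}.

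\subsubsection*{Superfluid density}
Let $\Psi_\alpha$ be a normalized ground state for $E_N(\alpha)$ and put $F=\Psi_\alpha/\Psi$. This function is bounded, since both wave functions are continuous and $\Psi>0$. Let $X$ be the sum of the displacements of all paths over $[-T',T']$, computed from their lifts to $\R$. The Feynman--Kac formula gives
\[
e^{-2T'(E_N(\alpha)-E_N)}=\E\Big[\overline{F(\omega(-T'))}\,F(\omega(T'))\,e^{i\alpha X/L}\Big].
\]

The configurations at times $\pm T'$ are determined by $\cY$. The displacement of an unrevealed segment on $e$ is $\ell h_e$, plus the offset of its final point from the centre of its column, minus the offset of its initial point. The sum of these offsets does not depend on the matching. Hence $X/L-\fw(J)$ is determined by $\cY$. By Theorem~\ref{thm:flow}(b),
\[
e^{-2T'(E_N(\alpha)-E_N)}\le\|F\|_{L^\infty}^2\,\E\big|\E[e^{i\alpha\fw(J)}\,|\,\cY]\big|\le\|F\|_{L^\infty}^2\,e^{-c\alpha^2T/n}.
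\]
Taking logarithms and letting $T\to\infty$, we obtain \eqref{eq:main-twist}. This proves Theorem~\ref{thm:main}.\qed

\end{document}
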